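\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{A short proof of the density of Lyapunov unstable elliptic equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of a theorem of Fayad, Paradela, Saprykina and Seara: a real-analytic integrable Hamiltonian with a non-degenerate indefinite elliptic equilibrium has arbitrarily small real-analytic perturbations, vanishing to any prescribed order, for which the equilibrium is Lyapunov unstable. The proof uses the energy as its small parameter, and therefore needs only three degrees of freedom instead of five.
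\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

An elliptic equilibrium of a Hamiltonian system is Lyapunov stable if the quadratic part of the Hamiltonian is definite. It is also stable for a generic system with two degrees of freedom. Arnold conjectured that instability is the rule in all other cases, the expected mechanism being the diffusion along resonances that he had found in \cite{Ar}.

Douady \cite{Do} constructed smooth unstable examples with a prescribed non-degenerate normal form. He used infinitely many perturbations with disjoint supports, which have no analytic counterpart. The first non-resonant analytic examples are due to Fayad \cite{Fa}, who used conserved actions as parameters. They have arbitrary indefinite frequencies in $d\ge4$ degrees of freedom, and Liouville frequencies for $d=3$.

Recently Fayad, Paradela, Saprykina and Seara \cite{FPSS} proved that, for $d\geq5$, every non-degenerate analytic integrable Hamiltonian with an indefinite elliptic equilibrium is a limit of unstable ones. In their proof three degrees of freedom carry the diffusion and two supply small parameters. They build a sequence of normally hyperbolic cylinders by averaging and induction, split their separatrices, and conclude with an extension of the genericity theorem of Gelfreich and Turaev \cite{GT17}.

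The purpose of this paper is to give a simpler proof of that theorem. Our unstable Hamiltonian is
\begin{equation}\label{eq:F}
F=\frac{F_0+g}{1+\Re G},
\end{equation}
where $g$ is a generic function invariant under a circle action, and $G$ is a generic first harmonic for the same action. The argument rests on three observations.

First, the level $\{F=\mu\}$ is the zero level of $F_0+g-\mu(1+\Re G)$. Thus the energy $\mu$ measures the breaking of the symmetry. It can be chosen after $F$, as small as we please, and no extra degree of freedom is needed.

Second, for $\mu=0$ the dynamics reduces to a family of twist maps, indexed by the momentum $J$ of the circle action. Minimizing the action gives periodic and heteroclinic orbits at any resonance, and for generic $g$ they are hyperbolic and transverse. Baire's theorem then replaces averaging and induction.

Third, the drift of $J$ is obtained by following a curve. We repeatedly select a piece of the curve on which $J$ gains an amount of order $\mu$ in a bounded time. This works near any periodic orbit whose rotation along the circle action is not a multiple of $\pi$, and when that condition fails we pass to another periodic orbit. We need neither the persistence of normally hyperbolic manifolds, nor KAM curves, nor scattering maps, nor any existing theorem on diffusion.

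Several ideas are borrowed. Creating hyperbolicity with a symmetric perturbation and then breaking the symmetry goes back to \cite{Ar}, and is also the scheme of \cite{FPSS}. A conserved quantity serves as a parameter in \cite{Fa}; the division in \eqref{eq:F} is the classical change of time. We exclude degenerate minima by controlling three derivatives, and pass from smooth to analytic perturbations by density, as is done in \cite{FPSS} following \cite{Ze,DZ}. Following minimizers along a resonance, with finitely many jumps, belongs to Mather's approach to diffusion \cite{Ma,BKZ}. Switching between periodic orbits to steer a slow variable appears in \cite{GT08}. The closest precedent for our drift argument is the work of Capi\'nski and Gidea \cite{CG}, who propagate discs satisfying cone conditions through finitely many excursions, each with a gain of first order.

\section{Main statements}

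\subsection{Functional setting}
We keep the spaces of \cite{FPSS}. Let $B^n_\rho\subset\R^n$ be the ball and $\mathbb B^n_\rho\subset\mathbb C^n$ the polydisk of radius $\rho$ about the origin, and let $\T=\R/2\pi\Z$. We write $\mathcal P^d_\rho$ for the space of real-analytic functions of $(q,p)$ with a bounded holomorphic extension to $\mathbb B^{2d}_\rho$, with the supremum norm. The equations of motion are $\dot q=\partial_pF$, $\dot p=-\partial_qF$. Put $I_j=(q_j^2+p_j^2)/2$. The set $\mathcal M^d_\rho(\omega)$ consists of those $F_0\in\mathcal P^d_\rho$ that depend only on $I$ and satisfy $F_0=\omega\cdot I+O(|I|^2)$.

Similarly, $\mathcal Q^d_{\rho,\sigma}$ is the space of real-analytic functions of $(\vartheta,I)\in\T^d\times B^d_\rho$ with a bounded holomorphic extension to $\T^d_\sigma\times\mathbb B^d_\rho$, where $\T^d_\sigma=\{|\operatorname{Im}\vartheta|<\sigma\}$. The set $\mathcal N^d_\rho(\omega)$ consists of its elements of the form $F_0(I)=\omega\cdot I+O(|I|^2)$.

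In both settings, let $N(I_1,I_2,I_3)$ be the restriction of $F_0$ to $I_4=\dots=I_d=0$, and put
\[
\bar\omega=\nabla N(0)=(\omega_1,\omega_2,\omega_3),\qquad A=D^2N(0).
\]
Our only non-degeneracy condition is the isoenergetic one:
\begin{equation}\label{H}
\text{the quadratic form $A$ is non-degenerate on the plane $\bar\omega^\perp$.}\tag{H}
\end{equation}
It is open, by Cauchy's estimates. It is dense, because $F_0+t(I_1^2+I_2^2+I_3^2)$ satisfies it for all but at most two values of $t$.

\subsection{Lyapunov instability for elliptic equilibria}
Let $U$ be a neighborhood of an equilibrium or of an invariant torus. The equilibrium or torus is \emph{$U$-Lyapunov unstable} if each of its neighborhoods contains a point whose forward orbit leaves $U$.

\begin{thmx}\label{thm:A}
Let $d\ge3$ and $\rho>0$. Let $\omega\in\R^d$ have non-zero entries, not all of the same sign, numbered so that both signs occur among $\omega_1,\omega_2,\omega_3$. Let $F_0$ belong to the open and dense subset of $\mathcal M^d_\rho(\omega)$ defined by \eqref{H}. Then there is a neighborhood $U\subset B^{2d}_\rho$ of the origin such that, for all $\delta>0$ and $l\in\mathbb N$, some $F\in\mathcal P^d_\rho$ has the following properties:
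\begin{itemize}
\item $|F-F_0|<\delta$ on $\mathbb B^{2d}_\rho$;
\item $F-F_0=O(|(q,p)|^{2l+1})$, so the origin is an elliptic equilibrium of $F$, with the same Birkhoff normal form as $F_0$ up to order $l$;
\item the origin is $U$-Lyapunov unstable for $F$.
\end{itemize}
\end{thmx}

For $d\geq5$ this gives \cite[Theorem A]{FPSS}. The statement also covers three degrees of freedom with Diophantine frequencies, a case left open in \cite{Fa}.

\subsection{Lyapunov instability for Lagrangian invariant tori}
The same proof gives \cite[Theorem C]{FPSS}, again from three degrees of freedom on.

\begin{thmx}\label{thm:B}
Let $d\geq3$ and $\rho,\sigma>0$, let $\omega\in\R^d$ have non-zero entries, and let $F_0\in\mathcal N^d_\rho(\omega)$ satisfy \eqref{H}. Then $\mathcal T=\T^d\times\{0\}$ has a neighborhood $U$ with the following property. For all $\delta>0$ and $l\geq1$ there is $F\in\mathcal Q^d_{\rho,\sigma}$, $\delta$-close to $F_0$ and with $F-F_0=O(|I|^{l+1})$, for which the invariant torus $\mathcal T$ is $U$-Lyapunov unstable.
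\end{thmx}

\subsection{Organization of the paper}
Section \ref{sec:proof} deduces both theorems from three statements: a description of the return map, the existence of chains of saddles, and diffusion along a chain. These are proved in Sections \ref{sec:return}, \ref{sec:chains} and \ref{sec:drift}. The classical results on planar maps that we use are stated in Sections \ref{sec:twist} and \ref{sec:saddles}.

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proof}

We work in the setting of Theorem \ref{thm:A}; the changes for Theorem \ref{thm:B} are listed at the end of this section. The functions $g$ and $G$ in \eqref{eq:F} will depend only on the first three pairs of variables. The subspace $\{q_j=p_j=0,\ j\geq4\}$ is then invariant, and we study the dynamics on it. Where $I_j>0$ we write $(q_j,p_j)=\sqrt{2I_j}\,(\sin\vartheta_j,\cos\vartheta_j)$.

We are free to replace $F_0$ by $-F_0$. Indeed, the flows of $F(q,p)$ and $-F(q,-p)$ are conjugate by $(q,p)\mapsto(q,-p)$, which preserves the actions.

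\subsection{The circle action}
A basis $(m_1,m_2,m_3)$ of $\Z^3$ defines angles $(x,\tau,\theta)$ and conjugate actions $(y,E,J)$ by
\[
\vartheta=xm_1+\tau m_2+\theta m_3,\qquad (y,E,J)=(m_1\cdot I,\ m_2\cdot I,\ m_3\cdot I).
\]

\begin{lem}\label{lem:basis}
After possibly replacing $F_0$ by $-F_0$, we can choose the basis so that:
\begin{enumerate}
\item $\partial_EN(0)>0$, so that near $0$ the level $\{N=0\}$ is a graph $E=-K(y,J)$;
\item $\partial_y^2K(0)>0$;
\item the curve $\{\partial_yK=\partial_yK(0)\}$ on this level has the form $I=Jv+O(J^2)$, where $v$ has positive entries.
\end{enumerate}
\end{lem}

\begin{proof}
By the sign condition, $\bar\omega^\perp$ meets the open positive octant. By \eqref{H} it contains a positive vector $v_0$ with $Av_0\cdot v_0\ne0$. For $m\in\R^3$ put $e=\bar\omega\times m\in\bar\omega^\perp$. If $m=Av_0$, then $e$ is non-zero and $A$-orthogonal to $v_0$. Hence, by \eqref{H}, $Ae\cdot e\neq0$, and the $A$-orthogonal complement of $e$ in $\bar\omega^\perp$ is spanned by a positive vector $v$.

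These two properties are open in $m$ and invariant under scaling, so they hold for some primitive $m=m_3\in\Z^3$. Since $v$ is not parallel to $e$, we have $m_3\cdot v\neq0$. Adjusting the sign of $m_3$, the length of $v$ and the sign of $F_0$, we get $m_3\cdot v=1$ and $Ae\cdot e>0$.

Complete $m_3$ to a basis. The vector $\bar\omega=\partial_yN(0)m_1+\partial_EN(0)m_2+\partial_JN(0)m_3$ is not parallel to $m_3$. So (1) holds after possibly exchanging $m_1,m_2$ and changing a sign. The Hessian $D^2K(0)$ is the form $A/\partial_EN(0)$ on $\bar\omega^\perp$, written in the coordinates $(y,J)$, in which the $y$-axis is $\R e$. This gives (2) and (3).
\end{proof}

\begin{rem}
One cannot always take $J=I_3$. If $A(-\omega_2,\omega_1,0)^T$ has positive entries, the curve in (3) for that choice does not enter the positive octant.
\end{rem}

The rotations $\theta\mapsto\theta+t$ are linear isometries of $\R^6$. A function has \emph{weight $j$} if they multiply it by $e^{ijt}$. Fix $l$ and put $L=\max(8,2l+1)$. Among the polynomials on $\R^6$ that are $O(|(q,p)|^L)$, consider the real ones of weight $0$ and the complex ones of weight $1$. Let $\cE_0$ and $\cE_1$ be their respective closures for the supremum norm $\|\cdot\|$ on $\mathbb B^6_{2\rho}$. These are separable Banach spaces.

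Let $g\in\cE_0$ and $G\in\cB_1:=\{G\in\cE_1:\|G\|<1/2\}$. The function $\Re G$ extends holomorphically from the real points, with norm at most $\|G\|$. So \eqref{eq:F} defines $F\in\mathcal P^d_\rho$, and
\begin{equation}\label{eq:close}
F-F_0=\frac{g-F_0\Re G}{1+\Re G}=O(|(q,p)|^L),\qquad \sup|F-F_0|\le2\|g\|+2\|G\|\sup|F_0| .
\end{equation}
On $\{F=\mu\}$, the vector field of $F$ is a positive multiple of that of
\begin{equation}\label{eq:Hmu}
H_\mu=(1+\Re G)(F-\mu)=F_0+g-\mu(1+\Re G).
\end{equation}

\subsection{Twist maps and the return map}\label{sec:twist}
Let $h(x,x')$ be a smooth function on $\R^2$, with $h(x+2\pi,x'+2\pi)=h(x,x')$ and $\sup\partial_{12}h<0$. It generates a twist map $f:(x,y)\mapsto(x',y')$ of $\T\times\R$ by $y=-\partial_1h$, $y'=\partial_2h$. A configuration $(x_j)\in\R^\Z$ is \emph{minimal} if no change of finitely many entries decreases $\sum h(x_j,x_{j+1})$. Minimal configurations correspond to orbits of $f$. We use the following facts; see \cite[\S\S3 and 5]{Ba} for the first three and \cite{MM} for the last.
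\begin{itemize}
\item[(M1)] A minimal configuration has a rotation number $\alpha$, with $|x_{j+n}-x_j-n\alpha|<2\pi$ for all $j,n$. If $x_{j+n}-x_j\in2\pi\Z$ for one $j$, then this difference is independent of $j$.
\item[(M2)] Let $\alpha=2\pi\ell/k$, with $\ell/k$ in lowest terms. The periodic minimal configurations of rotation number $\alpha$ are the minimizers of $W=\sum_{j=0}^{k-1}h(x_j,x_{j+1})$ under the constraint $x_{j+k}=x_j+2\pi\ell$. They exist and are totally ordered.
\item[(M3)] If $x^-<x^+$ are two consecutive ones, some minimal configuration lies strictly between them and is asymptotic to $x^\pm$ as $j\to\pm\infty$.
\item[(M4)] At a critical point of $W$ one has $\operatorname{tr}Df^k-2=\det D^2W\big/\prod_j(-\partial_{12}h(x_j,x_{j+1}))$. In particular, non-degenerate minimizers are hyperbolic.
\end{itemize}

Put $\alpha_0=2\pi\partial_yK(0)$ and $z=(x,y)$. Let $\Phi_\mu$ be the return map of $F$ to the section $\{\tau=0,\ F=\mu\}$, in the coordinates $(z,\theta,J)$.

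\begin{prop}\label{prop:return}
There are $c,C,\rho_0,\delta_0>0$, depending only on $F_0$, with the following property. For $g\in\cB_0:=\{g\in\cE_0:\|g\|<\delta_0\}$ and $0<J<3\rho_0$ there is a twist map $f_J$, whose generating function $h(x,x',J)$ is smooth in $(x,x',J,g)$. Let
\[
D=\{(x,x',J):0<J<3\rho_0,\ |x'-x-\alpha_0|<cJ\}\big/(2\pi,2\pi,0)\Z,
\]
and let $\Omega$ be the corresponding set of points $(z,J)$. Then:
\begin{enumerate}
\item Let $G\in\cB_1$. On each compact subset of $\Omega\times\T$ and for small $\mu$, the map $\Phi_\mu$ is defined and smooth, also in $\mu$, and the points of the section satisfy $|I|\le CJ$. Moreover
\begin{equation}\label{eq:skew}
\Phi_0(z,\theta,J)=(f_J(z),\theta+\nu(z,J),J),\qquad J\circ\Phi_\mu=J+\mu\Re u_G+O(\mu^2),
\end{equation}
where $\nu=-\partial_Jh$, and $u_G$ is a smooth function of weight $1$ that is linear and continuous in $G\in\cE_1$.
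\item The variations $\partial_gh\cdot\dot g$, $\dot g\in\cE_0$, are dense in $C^\infty(D)$. The functions $u_G$, $G\in\cE_1$, are dense among the smooth functions of weight $1$ on $\Omega\times\T$.
\item If $|\alpha-\alpha_0|<cJ/2$, the minimal orbits of $f_J$ with rotation number $\alpha$ lie in $\Omega$.
\end{enumerate}
\end{prop}

Here spaces of smooth functions carry the topology of convergence of all derivatives on compact sets.

\subsection{Chains of saddles}\label{sec:saddles}
From now on, periodic, homoclinic and heteroclinic orbits of $f_J$ are required to lie in $\Omega$. A \emph{saddle} is a hyperbolic periodic point. The \emph{phase} of a saddle $P$ of least period $k$ is $\bar\nu=\sum_{j=0}^{k-1}\nu(f_J^jP,J)$. Two saddles are \emph{related} if the unstable manifold of each meets the stable manifold of the orbit of the other transversally.

We use three standard facts \cite[Chapter 6]{KH}.
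\begin{itemize}
\item[(S1)] If a map is $C^r$ jointly in the point and a parameter, then so are its saddles and compact pieces of their invariant manifolds. The parameter may lie in a Banach space, as the proof by the implicit function theorem \cite{Ir} shows.
\item[(S2)] Being related is transitive, and each saddle in a cycle of transverse heteroclinic orbits has a transverse homoclinic point (the inclination lemma).
\item[(S3)] A saddle with a transverse homoclinic point is related to infinitely many saddles with transverse homoclinic points (Smale's horseshoe).
\end{itemize}
The orbits provided by (S2) and (S3) can be taken arbitrarily close to the closure of the given ones, hence in $\Omega$.

\begin{defn}
A \emph{link} over $[a,b]$ is a smooth family, for $J$ in a neighborhood of $[a,b]$, of saddles $P_J$ of $f_J$ with phase $\bar\nu(J)\notin\pi\Z$, and of transverse homoclinic points $Q_J\in W^u(P_J)\cap W^s(P_J)$. A \emph{chain} over $[a,b]$ is a partition $a=a_0<\dots<a_n=b$ with a link over each $[a_{i-1},a_i]$, such that the two saddles at each interior point $a_i$ are related.
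\end{defn}

\begin{thm}\label{thm:chains}
Let $[a,b]\subset(0,3\rho_0)$. For $g$ in a residual subset of $\cB_0$ there is a chain over $[a,b]$.
\end{thm}

\begin{thm}\label{thm:drift}
Suppose that $g\in\cB_0$ has a chain over $[a,b]$. Then for $G$ in a residual subset of $\cB_1$ the following holds. For every $\eps>0$ and all sufficiently small $\mu>0$, an orbit of $\Phi_\mu$ goes from $\{|J-a|\le\eps\}$ to $\{|J-b|\le\eps\}$, within a compact subset of $\Omega\times\T$ independent of $\mu$.
\end{thm}

\subsection{End of the proofs}
\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $U=B^{2d}_\rho\cap\{|J|<\rho_0\}$, which depends only on $F_0$. By Theorem \ref{thm:chains} and Baire's theorem, there is an arbitrarily small $g$ that has a chain over $[\rho_0/n,2\rho_0]$ for every $n\geq1$. Likewise, there is an arbitrarily small $G$ that satisfies the conclusion of Theorem \ref{thm:drift} for all these chains. By \eqref{eq:close}, the Hamiltonian \eqref{eq:F} has the first two required properties.

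For each $n\geq2$, take $\eps=\rho_0/n$. On a sufficiently low positive energy level we obtain an orbit of $F$ that starts with $|I|\le2C\rho_0/n$ and reaches $J>\rho_0$. So the origin is $U$-Lyapunov unstable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The actions $I_4,\dots,I_d$ are conserved, and we set them to zero. Use $\vartheta\mapsto-\vartheta$ to change the sign of $F_0$. Drop the positivity of $v_0$ and $v$ in Lemma \ref{lem:basis}, which is the only place where the sign condition was used. Define $\cE_0,\cE_1$ from the polynomials in $I_j,\cos\vartheta_j,\sin\vartheta_j$, $j\le3$, that are $O(|I|^L)$, with the supremum norm on $\T^3_{2\sigma}\times\mathbb B^3_{2\rho}$. In Section \ref{sec:return}, use a cone on which $|I|\le CJ$, and replace $|(q,p)|$ by $|I|$. The rest is unchanged.
\end{proof}

\section{The return map: proof of Proposition \ref{prop:return}}\label{sec:return}

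\subsection{Construction of the twist maps}
Let $\chi(I)$ be smooth on $\R^3\setminus\{0\}$, homogeneous of degree $0$, equal to $1$ near the ray $\R_+v$, and supported in a cone on which $I_1,I_2,I_3$ are all comparable to $J>0$. This cut-off serves only to define $f_J$ on the whole cylinder.

Since $L\geq8$, Cauchy's estimates show that the derivatives of $\chi g$ of order $j\le2$ in $(\vartheta,I)$ are $O(\|g\|J^{4-j})$. For small $\rho_0$ and $\delta_0$, the equation $N+\chi g=0$ therefore has, near $I=0$, the solution
\[
E=-K_g(x,y,\tau,J),\qquad K_g=K+O_{C^2}(\|g\|J^2),
\]
and $K_g=K$ for $|y|\geq CJ$. Outside a fixed small interval in $y$, which contains $\{|y|\le3C\rho_0\}$, continue $K_g=K$ to all $y\in\R$ with $\partial^2_yK$ between two positive constants.

Let $f_J$ be the map from $\tau=0$ to $\tau=2\pi$ of the time-periodic Hamiltonian $K_g(\cdot,J)$. Then
\begin{equation}\label{eq:near}
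f_J(x,y)=(x+2\pi\partial_yK(y,J),\,y)+O_{C^1}(\|g\|J^2).
\end{equation}
So $f_J$ is a twist map if $\delta_0$ is small. Its generating function is the action $h=\int(y\,dx-K_g\,d\tau)$ of the trajectory from $x$ to $x'$. By stationarity of the action, the derivative of $h$ with respect to a parameter is minus the integral of the corresponding derivative of $K_g$.

\subsection{Proof of (1)}
By \eqref{eq:near} and Lemma \ref{lem:basis}, a trajectory starting in $\Omega$ satisfies $I=Jv+O(cJ+J^2)$ for $0\le\tau\le2\pi$. Take $c$ and $\rho_0$ so small that it stays in the interior of $\{\chi=1\}$. It is then a trajectory of $H_0=F_0+g$, reparametrized by $\tau$, with $\dot\tau=\partial_EH_0>0$. Since $d\theta/d\tau=\partial_JK_g$, we get $\nu=-\partial_Jh$. The map $\Phi_\mu$ exists for small $\mu$ by the implicit function theorem.

For a function $\psi$ on $\R^6$, let $R\psi=\int\psi\,dt$ be its integral along these trajectories of $H_0$, from $\tau=0$ to $\tau=2\pi$. This is a function on $\Omega\times\T$, and $R$ preserves weights. By \eqref{eq:Hmu}, $\dot J=-\partial_\theta H_\mu=\mu\Re(iG)$. Hence \eqref{eq:skew} holds with $u_G=iRG$.

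\subsection{Proof of (2)}
Where $\chi=1$ we have $\partial_gK_g\cdot\dot g=\dot g/\partial_EH_0$, so $\partial_gh\cdot\dot g=-R\dot g$. We must therefore approximate, for $j=0,1$, any compactly supported smooth function $V$ of weight $j$ on $\Omega\times\T$ by elements of $R\cE_j$.

Extend $V$ as a constant along the trajectories, for $0<\tau<2\pi$. Multiply it by $\dot\tau$ and by a bump function of $\tau\in(0,2\pi)$ with integral $1$. Extend the result off the energy level by means of a cut-off in $E+K_g$. This gives a smooth function $\psi$ of weight $j$, compactly supported away from the origin, with $R\psi=V$.

By Weierstrass' theorem, $\psi/|(q,p)|^{2L}$ is a $C^\infty$ limit of polynomials. Project these to weight $j$ by integrating over the circle action, and multiply them by $|(q,p)|^{2L}$. We obtain elements of $\cE_j$ that converge to $\psi$, and their images under $R$ converge to $V$.

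\subsection{Proof of (3)}
Let $\Delta_j=x_{j+1}-x_j$. By \eqref{eq:near}, $|\Delta_{j+1}-\Delta_j|\le C\delta_0J^2$, so $|x_{j+n}-x_j-n\Delta_j|\le Cn^2\delta_0J^2$. With (M1) this gives
\[
|\Delta_j-\alpha|\le 2\pi/n+Cn\delta_0J^2\qquad\text{for all }n\ge1 .
\]
Take $n=\lceil8\pi/(cJ)\rceil$. If $\delta_0$ is small compared with $c^2$, the right side is at most $cJ/2$. Hence $|\Delta_j-\alpha_0|<cJ$. \qed

\section{Chains of saddles: proof of Theorem \ref{thm:chains}}\label{sec:chains}

\subsection{Parametric transversality}
We need only the elementary case of the transversality theorem.

\begin{lem}\label{lem:sard}
Let $\cE$ be a separable Banach space, and let $\Psi(s,g)$ be a $C^1$ map from an open subset of $\R^n\times\cE$ to $\R^{n+1}$. If $\partial_g\Psi$ is onto at each zero of $\Psi$, then the set of $g$ for which $\Psi(\cdot,g)$ has a zero is meagre.
\end{lem}

\begin{proof}
By separability it suffices to work near one zero. There is a splitting $g=(t,g')\in\R^{n+1}\oplus\cE'$ in which the zero set is locally a $C^1$ graph $t=t(s,g')$, with $s$ and $g'$ in closed balls. Its projection to $\cE$ is closed, because $s$ ranges over a compact set. The projection meets each slice $g'=\mathrm{const}$ in a $C^1$ image of an $n$-ball, which is a null set. So it has empty interior.
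\end{proof}

In this section $\Psi$ will be a $C^1$ function of $s$ and of $h\in C^6(D')$, for a compact domain $D'\subset D$. By Proposition \ref{prop:return}(2), \emph{we may test surjectivity with arbitrary smooth variations of $h$}, since a dense subspace of $\R^{n+1}$ is the whole space.

\subsection{Generic properties of the twist maps}
Fix $\alpha=2\pi\ell/k$, with $\ell/k$ in lowest terms, $k\geq3$ and $|\alpha-\alpha_0|<ca/2$. In this section all minimal configurations have rotation number $\alpha$. For $J\in[a,b]$ they lie in $\Omega$, by Proposition \ref{prop:return}(3).

\begin{prop}\label{prop:generic}
For $g$ in a residual subset of $\cB_0$, the following hold for every $J\in[a,b]$.
\begin{enumerate}
\item The minimizers of $W$ are non-degenerate, and hence are saddles.
\item The heteroclinic orbits given by \textup{(M3)} are transverse.
\item At most one orbit of saddles has its phase in $\pi\Z$.
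\end{enumerate}
\end{prop}

\begin{proof}
A counterexample consists of $g$, $J$ and one or two periodic or asymptotically periodic configurations. For given periods and rotation numbers, the counterexamples form a separable metric space, with the uniform distance on configurations. It therefore suffices to show that those near a given one are zeros of a map $\Psi$ as in Lemma \ref{lem:sard}.

\smallskip
\noindent(1) Let $(x_j)$ be a degenerate minimizer. The matrix $D^2W$ is positive semi-definite. Its off-diagonal entries are negative for cyclically adjacent indices, and zero otherwise. So if $(\xi_j)$ is in its kernel, then so is $(|\xi_j|)$, and the $j$-th row shows that $\xi_j=0$ forces $\xi_{j\pm1}=0$. Thus no non-zero vector of the kernel has $\xi_0=0$, and the Hessian of $W$ in $x_1,\dots,x_{k-1}$ is positive definite.

Eliminate these variables by the implicit function theorem. We get a function $w(x)$ of $x$ near $x_0$, depending on $(J,h)$. A degenerate minimizer of $W$ is a degenerate minimum of $w$, hence a zero of
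\[
\Psi(x,J,h)=(w',w'',w''').
\]
By (M1), the points $x_0,\dots,x_{k-1}$ are distinct modulo $2\pi$. If $V$ is a function on $\T$ supported close to $x_0$, adding $V(x)$ to $h(x,x',J)$ therefore adds $V$ to $w$. So $\partial_h\Psi$ is onto $\R^3$, and Lemma \ref{lem:sard} applies with $s=(x,J)$.

\smallskip
\noindent(2) Let $(x_j)$ be as in (M3), and suppose that the invariant manifolds of the two saddles are tangent along it. By the twist condition, the common tangent is not vertical at two consecutive points. After a shift of the index, the two manifolds are thus graphs $y=Y^u(x)$ and $y=Y^s(x)$ near the point of index $0$. Put $S=Y^u-Y^s$.

For $x$ near $x_0$, let $x_j(x)$ be given by the backward orbit of $(x,Y^u(x))$ for $j\le0$, and by the forward orbit of $(x,Y^s(x))$ for $j\geq0$. The series
\[
w(x)=\sum_{j\in\Z}\big[h(x_j(x),x_{j+1}(x),J)-h(x_j,x_{j+1},J)\big]
\]
converges exponentially together with its derivative, which telescopes to $w'=S$. Replacing $x_j$ by $x_j(x)$ for $|j|\le n$ does not decrease the action. Letting $n\to\infty$, we get $w\geq0=w(x_0)$. A tangency is therefore a degenerate minimum of $w$, hence a zero of
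\[
\Psi(x,J,h)=(S,S',S''),
\]
which is $C^1$ by (S1).

Modulo $2\pi$, the point $x_0$ differs from the other $x_j$, by (M1). It also differs from their accumulation points, which lie on $x^\pm$, because $x^-$ and $x^+$ are consecutive. So if $V$ is supported close to $x_0$, adding $V(x)$ to $h$ leaves $Y^u$ unchanged and replaces $Y^s$ by $Y^s-V'$. Again $\partial_h\Psi$ is onto $\R^3$.

\smallskip
\noindent(3) Suppose that two distinct orbits of saddles of $f_{J_0}$ have phases $\pi n_1$ and $\pi n_2$. Let $\bar\nu_1,\bar\nu_2$ be the phases of their continuations, and put
\[
\Psi(J,h)=(\bar\nu_1-\pi n_1,\ \bar\nu_2-\pi n_2).
\]
Adding $(J-J_0)V(x,x')$ to $h$ leaves $f_{J_0}$ unchanged and subtracts $V$ from $\nu(\cdot,J_0)$. The two orbits are disjoint, so $\partial_h\Psi$ is onto $\R^2$. Lemma \ref{lem:sard} applies with $s=J$.
\end{proof}

\subsection{Construction of the chain}
Take $g$ as in Proposition \ref{prop:generic}, and let $J_0\in[a,b]$. The minimal periodic points of $f_{J_0}$ form a compact discrete set, so there are finitely many. By (M3) and Proposition \ref{prop:generic}(2), they are joined in their cyclic order by transverse heteroclinic orbits. By (S2) and (S3), infinitely many saddles with transverse homoclinic points are related to all of them. By Proposition \ref{prop:generic}(3), one of these saddles has its phase outside $\pi\Z$.

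This saddle and its homoclinic point continue to a link over an interval around $J_0$. A limit of minimizers is a minimizer, so for $J$ near $J_0$ every minimal periodic point of $f_J$ continues one of $f_{J_0}$. After shrinking the interval, the saddle $P_J$ of the link is therefore related to every minimal periodic point of $f_J$.

By compactness, we can partition $[a,b]$ into finitely many pieces, each contained in such an interval. At an interior point of the partition, the two saddles are related to the same minimal periodic point, and hence to each other. \qed

\section{Diffusion along a chain: proof of Theorem \ref{thm:drift}}\label{sec:drift}

Until Section \ref{sec:end} we consider a single link, over an interval that we again call $[a,b]$. If its saddles have period $k$, we replace $\Phi_\mu$ and $f_J$ by their $k$-th iterates, and $\nu$ and $u_G$ by their Birkhoff sums of length $k$, denoted by $\nu$ and $u$. Then \eqref{eq:skew} still holds, $P_J$ is fixed, and $\bar\nu(J)=\nu(P_J,J)$. All orbits below stay near the periodic and connecting orbits of the chain, and so in a compact subset of $\Omega\times\T$.

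\subsection{The gain along a homoclinic orbit}
Since $e^{i\bar\nu}\neq1$, we can define
\[
\phi(z,\theta,J)=\frac{u(P_J,\theta,J)}{1-e^{i\bar\nu(J)}},\qquad \tilde u=u+\phi\circ\Phi_0-\phi,\qquad \tilde J=J+\mu\Re\phi .
\]
The function $\tilde u$ has weight $1$ and vanishes on the cylinder $\{z=P_J\}$, and
\begin{equation}\label{eq:gain}
\tilde J\circ\Phi_\mu=\tilde J+\mu\Re\tilde u+O(\mu^2).
\end{equation}
Consider the Melnikov sum
\[
M(J)=\sum_{j\in\Z}\tilde u\big(\Phi_0^j(Q_J,0,J)\big)\in\mathbb C .
\]

\begin{lem}\label{lem:melnikov}
For $G$ in a residual subset of $\cE_1$, the function $M$ has no zero in $[a,b]$.
\end{lem}

\begin{proof}
As $|j|\to\infty$, the difference $f_J^jQ_J-P_J$ and its $J$-derivative decay exponentially, while the $J$-derivative of the angle is $O(|j|)$. So the series can be differentiated in $J$, and $M$ is $C^1$ in $(J,G)$ and linear in $G$.

For fixed $J$, the sum $M(J)$ is a continuous linear functional of $u_G$. On a smooth function $V$ of weight $1$, supported close to the circle $\{Q_J\}\times\T\times\{J\}$, this functional takes the value $V(Q_J,0,J)$, which is arbitrary. By Proposition \ref{prop:return}(2), the map $G\mapsto M(J)$ is onto $\mathbb C=\R^2$. Apply Lemma \ref{lem:sard} with $s=J$.
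\end{proof}

Fix such a $G\in\cB_1$, and put $\beta=\frac1{12}\min_{[a,b]}|M|>0$.

\subsection{Arcs near the saddle}
Near $P_J$, take coordinates $z=(\xi,\eta)$, smooth in $J$, in which the local unstable and stable manifolds are $\{\eta=0\}$ and $\{\xi=0\}$. There, replace $\theta$ by
\[
\theta-\sum_{j\geq1}\big[\nu(f_J^{-j}(\xi,0),J)-\bar\nu(J)\big].
\]
The series converges exponentially with all its derivatives. On $\{\eta=0\}$, the map $\Phi_0$ now adds exactly $\bar\nu(J)$ to $\theta$.

Write $Y=(\eta,\theta,J)$, and denote images under $\Phi_0$ by primes. By construction, $\partial_Y\xi'=O(\xi)$ and $\partial_\xi Y'=O(\eta)$. On the cylinder, $D\Phi_0$ multiplies $\dot\xi$ by the unstable eigenvalue $\lambda(J)$, and sends $\dot Y$ to
\[
\big(\lambda^{-1}\dot\eta,\ \dot\theta+O(|\dot\eta|+|\dot J|),\ \dot J\big).
\]
We use the norm $|\dot Y|=|\dot\eta|+t|\dot\theta|+|\dot J|$, with $t>0$ so small that the latter map has norm less than $\min|\lambda|$. The \emph{slope} of a tangent vector is $s=|\dot Y|/|\dot\xi|$. It follows that there are $\kappa<1$ and $C$ such that, for all small $r$, in the box $B=\{|\xi|,|\eta|\le r\}$ we have
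\begin{align}
|\xi|&\le\kappa|\xi'|, & |\eta'|&\le\kappa|\eta|,\label{eq:box}\\
|\dot\xi|&\le\kappa|\dot\xi'|, & s'&\le\kappa s+C|\eta|\qquad\text{if $s\le1$ or $\xi=0$}.\label{eq:cone}
\end{align}
Since $\tilde u=O(|\xi|+|\eta|)$, \eqref{eq:box} bounds the sum of $|\tilde u|$ along an orbit segment in $B$ by $O(r)$, whatever its length. Fix $r\le1/4$ so small that
\begin{equation}\label{eq:loss}
\sum|\tilde u|\le\beta\quad\text{along every orbit segment of $\Phi_0$ contained in $B$.}
\end{equation}

Let $\Lambda=\max\{1/r,\,2C/(1-\kappa)\}$ and $\kappa_1=(1+\kappa)/2$. Whenever \eqref{eq:cone} applies,
\begin{equation}\label{eq:size}
s'+\Lambda|\eta'|\le\kappa_1\,(s+\Lambda|\eta|).
\end{equation}
The \emph{size} of a $C^1$ graph $Y=Y(\xi)$ is the supremum of $s+\Lambda|\eta|$ along it. An \emph{arc} is a graph over $[-r,r]$ of size at most $1$; it is contained in $B$. The arcs of size $0$ are the \emph{fibers} $\{(\xi,0,\theta,J):|\xi|\le r\}$.

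\begin{lem}\label{lem:arcs}
\begin{enumerate}
\item For small $\mu$, the image under $\Phi_\mu$ of an arc of size $S$ contains an arc of size at most $\kappa_1S+O(\mu)$.
\item Let a $C^1$ curve cross $\{\xi=0\}$ transversally in the interior of $B$, and let $\eps>0$. Then an iterate of $\Phi_0$ maps a piece of the curve, without leaving $B$, onto an arc of size less than $\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a graph of size $S\le1$ over $[-r',r']$, with $r'\le r$. By \eqref{eq:box}, \eqref{eq:cone} and \eqref{eq:size}, its image under $\Phi_0$ is a graph of size at most $\kappa_1S$ over an interval containing $[-r'/\kappa,r'/\kappa]$. As $\Phi_\mu=\Phi_0+O_{C^1}(\mu)$, this proves (1).

For (2), apply \eqref{eq:size} along the orbit of the crossing point, where $\xi=0$. After finitely many steps, a short piece of the curve has become a graph of size at most $1$ over some $[-r',r']$. Now iterate the previous paragraph, discarding at each step the part where $|\xi|>r$.
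\end{proof}

\subsection{Crossing a link}

\begin{lem}\label{lem:excursion}
Every fiber with $J\in[a,b]$ has, in its interior, a piece that some $\Phi_0^n$ maps onto an arc of size less than $1$, and on which $\sum_{j=0}^{n-1}\Re\tilde u\circ\Phi_0^j>2\beta$.
\end{lem}

\begin{proof}
For every large $m$, the fiber contains a point $X_m$ above $f_J^{-m}Q_J$. Since $\Phi_0$ adds $\bar\nu$ to $\theta$ on $\{\eta=0\}$ and $\tilde u$ has weight $1$, the sum of $\tilde u$ along the whole orbit of $X_m$ is $e^{i(\theta_0+m\bar\nu)}M(J)$, with $\theta_0$ independent of $m$.

As $\bar\nu\notin\pi\Z$, the rotation by $\bar\nu$ has order at least $3$, possibly infinite. Its forward orbits therefore visit every closed interval of length $2\pi/3$ infinitely often. So we can choose $X=X_m$ for which the real part of the sum is at least $|M(J)|/2\geq6\beta$.

The backward orbit of $X$ lies in $B$, and its forward orbit lies in the interior of $B$, on $\{\xi=0\}$, from some time $n_0$ on. By \eqref{eq:loss}, the sum of $\Re\tilde u$ over the times $0\le j<n_0$ is at least $4\beta$ at $X$. Hence it exceeds $3\beta$ on a short piece of the fiber around $X$. The image of this piece under $\Phi_0^{n_0}$ crosses $\{\xi=0\}$ transversally, because $Q_J$ is a transverse homoclinic point. Apply Lemma \ref{lem:arcs}(2). By \eqref{eq:loss}, the additional steps cost at most $\beta$.
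\end{proof}

\begin{lem}\label{lem:link}
Let $\eps>0$ be small, and let $\mu>0$ be small depending on $\eps$. Every arc of size at most $\eps$ in $\{|J-a|\le\eps\}$ has an iterate under $\Phi_\mu$ that contains an arc of size at most $\eps$ in $\{|J-b|\le\eps\}$.
\end{lem}

\begin{proof}
The conclusion of Lemma \ref{lem:excursion} persists, with the same $n$, under $C^1$-small changes of the curve and of the map. The fibers with $J\in[a,b]$ form a compact family. Hence there is $n_1$ such that, for small $\eps$ and $\mu$, that conclusion holds for $\Phi_\mu$, with some $n\le n_1$, for every arc $\gamma$ of size at most $\eps$ in $\{a-2\eps\le J\le b\}$.

Choose $n_2$ with $\kappa_1^{n_2}<\eps/2$, and follow these $n$ steps by $n_2$ applications of Lemma \ref{lem:arcs}(1). For small $\mu$ we arrive at an arc of size at most $\eps$. The inequalities \eqref{eq:box} hold for $\Phi_\mu$ up to $O(\mu)$, so the sum of $|\tilde u|$ over the last $n_2$ steps is at most $\beta+O(\mu)$. By \eqref{eq:gain}, we have shown the following. \emph{In at most $n_1+n_2$ steps, a piece of $\gamma$ is mapped onto an arc of size at most $\eps$, and $\tilde J$ increases by at least $\beta\mu-O(\mu^2)\geq\beta\mu/2$ at every point of that piece.}

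Start from the given arc, and repeat this operation as long as the arc lies in $\{J\le b\}$. Each repetition raises the minimum of $\tilde J$ on the arc by at least $\beta\mu/2$. Since $\tilde J=J+O(\mu)$, the arcs stay in $\{J\geq a-2\eps\}$ and the process stops. On the last arc, $b<\max J\le b+O(\mu)$, and $J$ oscillates by at most $2r\eps\le\eps/2$. So this arc lies in $\{|J-b|\le\eps\}$.
\end{proof}

\subsection{Passing from one link to the next}\label{sec:end}
We return to the whole chain $a=a_0<\dots<a_n=b$ and to the original maps. Take $G\in\cB_1$ satisfying Lemma \ref{lem:melnikov} for each link. We choose numbers $\eps_n,\dots,\eps_1\in(0,\eps]$, in this order, with $\eps_i$ small enough for Lemma \ref{lem:link} on the $i$-th link.

Suppose that $\eps_{i+1}$ has been chosen. The two saddles at $J=a_i$ are related. So each fiber of the $i$-th link at that level has an iterate under $\Phi_0$ that crosses $\{\xi=0\}$ transversally in the box of the next link. By Lemma \ref{lem:arcs}(2), a further iterate contains an arc of the next link, of size less than $\eps_{i+1}$, in $\{J=a_i\}$. These fibers form a compact family. Hence, if $\eps_i$ and $\mu$ are small, every arc of the $i$-th link of size at most $\eps_i$ in $\{|J-a_i|\le\eps_i\}$ has an iterate under $\Phi_\mu$ containing an arc of the next link of size at most $\eps_{i+1}$ in $\{|J-a_i|\le\eps_{i+1}\}$.

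Now let $\mu>0$ satisfy these finitely many smallness conditions. Start from a fiber of the first link at $J=a$, and apply Lemma \ref{lem:link} and the previous paragraph alternately. Some point of the fiber reaches $\{|J-b|\le\eps\}$. This proves Theorem \ref{thm:drift}, and with it Theorems \ref{thm:A} and \ref{thm:B}. \qed

\end{document}
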